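\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\PP{\mathbb{P}}\def\EE{\mathbb{E}}\def\RR{\mathbb{R}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cH{\mathcal{H}}\def\cN{\mathcal{N}}
\def\bG{\mathbf{G}}\def\bV{\mathbf{V}}\def\bW{\mathbf{W}}
\def\bY{\mathbf{Y}}\def\bZ{\mathbf{Z}}
\def\bc{\mathbf{c}}\def\be{\mathbf{e}}\def\bh{\mathbf{h}}\def\bk{\mathbf{k}}
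\def\bmm{\mathbf{m}}\def\bo{\mathbf{o}}\def\br{\mathbf{r}}\def\bs{\mathbf{s}}
\def\bv{\mathbf{v}}\def\bw{\mathbf{w}}\def\by{\mathbf{y}}\def\bz{\mathbf{z}}
\def\bth{\boldsymbol{\theta}}\def\bvt{\boldsymbol{\vartheta}}
\def\bla{\boldsymbol{\lambda}}\def\bxi{\boldsymbol{\xi}}
\def\bze{\boldsymbol{\zeta}}\def\bep{\boldsymbol{\varepsilon}}
\def\bOm{\boldsymbol{\Omega}}\def\bSi{\boldsymbol{\Sigma}}
\def\sA{\mathsf{A}}\def\sB{\mathsf{B}}\def\sC{\mathsf{C}}
\def\sP{\mathsf{P}}\def\sQ{\mathsf{Q}}
\def\Id{\operatorname{Id}}\def\op{\mathrm{op}}\def\BL{\mathrm{BL}}
\def\spn{\operatorname{span}}\def\diag{\operatorname{diag}}
\def\<{\langle}\def\>{\rangle}

\title[State evolution for non-linear models]{State Evolution and Universality of First-Order Algorithms for Non-Linear Models and Deep Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
State evolution describes Approximate Message Passing (AMP) and other
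first-order algorithms that use their data by multiplying a random matrix with a
bounded number of vectors. This leaves out the training of a neural network whose
width is proportional to the input dimension $d$, on a data set whose size is
proportional to the number of weights.

We prove a state evolution for first-order algorithms applied to a general
non-linear model, in which no data matrix need be present. It replaces the $n$
samples by one Gaussian field on parameter space for each iteration. Under moment
and continuity conditions, it is valid for all bounded and uniformly continuous
update rules, separable or not, if and only if the outputs of the model at fixed
parameters satisfy a central limit theorem. We verify these conditions for
centered networks of any fixed depth with any smooth Lipschitz activations, width
$d$, and $n\asymp d^2$ samples. This gives exact asymptotics for any fixed number
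of projected or spectrally clipped gradient steps, with all layers trained and
all samples reused. It also gives a consistent estimate of the test error from a
single training run.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known exactly about learning dynamics in high dimensions comes
from one principle. If an algorithm alternates between non-linear maps and
multiplication by a Gaussian matrix $\bW$ or its transpose, then each product is
asymptotically a Gaussian vector plus a linear combination of earlier iterates.
This \emph{state evolution} was proved for AMP in \cite{Bolthausen,BM}, for
non-separable non-linearities in \cite{BMN}, and for gradient methods in
\cite{CCM,Gerbelot}. For separable algorithms it is universal over large classes
of matrices \cite{BLM,ChenLam,DLS,WZF,DGPZ}. Lovig, Wang, and Fan \cite{LWF} showed
that universality can fail for non-separable algorithms, and gave a sufficient
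condition on the non-linearities when $\bW$ has independent entries. Nguyen, Lu,
and Sen \cite{NLS} recently proved universality for rank-one quadratic sensing
with spectral denoisers.

In these works the parameter meets the data through a linear map. In general,
one fits a model $F(\bth;x)$ with $\bth\in\RR^p$ to independent samples
$x_1,\ldots,x_n$. A first-order algorithm then alternates between a forward pass
and a backward pass:
\begin{equation}\label{eq:alg}
\begin{aligned}
\bz_t&=\big(F(\bth_t;x_i)\big)_{i=1}^n, &\qquad \bv_t&=f_t(\bz_1,\ldots,\bz_t),\\
\by_t&=\sum_{i=1}^n \bv_t[i]\,\nabla F(\bth_t;x_i), &
\bth_{t+1}&=g_t(\by_1,\ldots,\by_t).
\end{aligned}
\end{equation}
For gradient descent, $\bv_t$ lists the derivatives of the losses and $\by_t$ is
the gradient of the empirical risk. If $F$ is linear in $\bth$, then
$\bz_t=\bW\bth_t$ and $\by_t=\bW^\top\bv_t$.

The main example we have in mind is a network whose width is proportional to the
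input dimension $d$, with $n\asymp p\asymp d^2$. A single forward pass now
multiplies the input matrix by order $d$ vectors, which can determine that matrix
completely. The conditioning arguments behind state evolution then have no
randomness left to use. Rigorous descriptions of training are known in other
limits: bounded width with $n\asymp d$ \cite{CCM,HanImaizumi}, infinite width with a
fixed data set \cite{YangHu}, and one gradient step at proportional width with
$n\asymp d$ \cite{Ba}. At proportional width with $n\asymp d^2$, there are
heuristic theories for two-layer networks, either with quadratic activation
\cite{MBB} or with a fresh sample at each step \cite{ZBG}.

One way to make \eqref{eq:alg} tractable is to replace the random functions
$F(\,\cdot\,;x_i)$ by independent Gaussian fields with the same covariance. Such
Gaussian models are studied in \cite{MontanariSubag,KamaliUrbani}. Montanari and
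Urbani \cite{MontanariUrbani} use one as an approximation to a two-layer network,
and find good agreement with simulations. The replacement is not always exact.

\begin{example}[Failure of universality]\label{ex:fail}
Let $p=n$. If $F(\bth;x)=\tanh(\<\bth,x\>/\sqrt n)$ with $x\sim\cN(0,\Id)$ and
$\|\bth_1\|_2=\sqrt n$, then $\bz_1$ has bounded entries, while its Gaussian
counterpart does not. If $F(\bth;x)=\<\bth,x\>/\sqrt n$ with $x$ uniform on
$\{\pm1\}^n$ and $\bth_1=(\sqrt n,0,\ldots,0)$, then $\bz_1$ has entries $\pm1$.
The second mechanism is the one behind \cite[Example 1.1]{LWF}.
\end{example}

Both failures can be seen by evaluating the model at a fixed parameter on a single
sample. One might expect further failures from the dependence of $\bth_t$ on the
data, since $\by_t$ reveals order $n$ numbers about the samples. We show that, for
regular models, there are none:
\begin{center}
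\emph{If the outputs of a model are asymptotically Gaussian at fixed parameters,\\
then its training dynamics are those of the Gaussian model.}
\end{center}

\subsection{Main results}

\begin{enumerate}
\item We define a state evolution for \eqref{eq:alg} that depends on the model only
through the kernel $K(\bth,\bth')=\EE F(\bth;x)F(\bth';x)$. Under moment and
continuity conditions on $F$, it holds for all bounded and uniformly continuous
$f_t,g_t$ if and only if $F$ satisfies a central limit theorem at fixed parameters
(Theorem \ref{thm:main}). Deviations have probability at most $e^{-cn}$. No
separability, polynomial approximability, or non-degeneracy is assumed.
\item We verify the hypotheses for centered networks of any fixed depth with
$n\asymp d^2$ (Theorem \ref{thm:net}). All layers are trained, in a scaling where
one step can change each weight matrix by an amount comparable to its size. To our
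knowledge, this is the first rigorous mean-field description of the training of
deep non-linear networks in this regime.
\item We show that a small random dither in $\bv_t$ allows the test error at every
iteration to be estimated consistently without held-out data (Corollary
\ref{cor:test}). The estimate uses no knowledge of $K$ and no second derivatives.
\end{enumerate}
These rest on a comparison that requires no continuity of the algorithm:
\begin{enumerate}
\setcounter{enumi}{3}
\item If suitable noise of any fixed positive size is added to $\bz_t$ and $\by_t$,
then the density of the trajectory is within a factor $e^{o(n)}$ of its density in
the Gaussian model, at every point and for all bounded measurable update rules
(Theorem \ref{thm:density}).
\end{enumerate}

For models that are linear in their parameters, a central limit theorem at fixed
parameters is known to imply universality of empirical risk minimization
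\cite{HuLu,MontanariSaeed}. Our hypothesis is modeled on that one. The plan of
comparing trajectory laws up to a factor $e^{o(n)}$, and then transferring
exponential concentration, is due to Dembo, Lubetzky, and Zeitouni \cite{DLZ} in the
setting of Langevin spin glass dynamics.

The results have the following limits. The number of iterations is fixed, the loss
derivatives are bounded, and the iterates lie in a prescribed convex set. For
networks, this means that the weights or the gradients are spectrally clipped. For
general activations we also use a centered parametrization, described in Section
\ref{sec:net}. As in \cite{LWF}, the state evolution is defined by
$n$-dependent Gaussian expectations, and we do not reduce these to a closed scalar
system.

\subsection{Notation and conventions}

All objects may depend on $n$, except for quantities called constants or fixed.
Constants $C,c>0$ may change from line to line. An event holds \emph{with
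exponentially high probability} (w.e.h.p.) if its probability is at least
$1-e^{-cn}$ for some $c>0$ and all large $n$.

We write $\bv[i]$ for coordinates, $\bz_{1:t}=(\bz_1,\ldots,\bz_t)$, and $\odot$ for
the entrywise product. On any Euclidean space, $\|\cdot\|_n=n^{-1/2}\|\cdot\|_2$. An
unmarked $\nabla F$ is a gradient in $\bth$, and $\nabla_1K$ is the gradient in the
first argument. The norm $\|X\|_{\psi_1}=\inf\{r:\EE e^{|X|/r}\le2\}$ is equivalent
to $\sup_{q\ge2}\|X\|_{L^q}/q$. The bounded-Lipschitz distance between the laws of
two random vectors is $d_\BL$.

\section{Universality for non-linear models}\label{sec:results}

\subsection{Models and algorithms}

Let $x,x_1,\ldots,x_n$ be i.i.d.\ in an arbitrary measurable space, and let
$F(\,\cdot\,;x)$ be continuously differentiable on a set $\Theta\subset\RR^p$. We
record values and directional derivatives together by
\[X_u=X_u(x)=F(\bth;x)+\<\bla,\nabla F(\bth;x)\>,\qquad u=(\bth,\bla)\in\Theta^2.\]

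\begin{assumption}\label{ass:model}
There are constants $L\ge1$ and $\gamma\in(0,1]$ such that:
\begin{enumerate}
\item $\Theta$ is compact, convex, and symmetric, with non-empty interior. Moreover
$p\le Ln$, $\|\bth\|_n\le L$ on $\Theta$, and $\PP[\bxi\in L\Theta]\to1$ for
$\bxi\sim\cN(0,\Id_p)$.
\item $\EE X_u=0$, and $\limsup_n\sup_u\EE e^{s|X_u|}<\infty$ for each fixed $s>0$.
\item $\|X_u-X_{u'}\|_{\psi_1}\le L\|u-u'\|_n^\gamma$ for all $u,u'\in\Theta^2$.
\end{enumerate}
\end{assumption}

Let $G$ be the centered Gaussian field on $\Theta$ with covariance
$K(\bth,\bth')=\EE F(\bth;x)F(\bth';x)$. By (3) and Kolmogorov's criterion, it has a
continuously differentiable version. The {\bf Gaussian model} replaces the
functions $F(\,\cdot\,;x_i)$ in \eqref{eq:alg} by independent copies of $G$. It
satisfies Assumption \ref{ass:model} after enlarging $L$.

\begin{definition}\label{def:clt}
The model is {\bf pointwise Gaussian} if, for each fixed $k$,
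\[\lim_{n\to\infty}\ \sup_{\bth_1,\ldots,\bth_k\in\Theta}
d_\BL\Big(\big(F(\bth_j;x)\big)_{j\le k},\ \big(G(\bth_j)\big)_{j\le k}\Big)=0.\]
\end{definition}

We measure the outputs of the forward and backward passes in the norms
\[\|\bz\|_*=\frac1n\sum_{i=1}^n|\bz[i]|,\qquad
\|\by\|_*=\frac1n\sup_{\bla\in\Theta}\<\bla,\by\>,\]
which satisfy $\|\bz\|_*\le\|\bz\|_n$ and $\|\by\|_*\le L\|\by\|_n$. The norm of a
tuple is the sum of the norms of its members. We write $\bth_1=g_0$ for the
deterministic initialization.

\begin{definition}
The algorithm \eqref{eq:alg} is {\bf admissible} if each $f_t$ has values in
$[-L,L]^n$, each $g_t$ has values in $\Theta$, and
\[\|f_t(\bz)-f_t(\bz')\|_n\le\omega(\|\bz-\bz'\|_*),\qquad
\|g_t(\by)-g_t(\by')\|_n\le\omega(\|\by-\by'\|_*)\]
for a fixed increasing function $\omega$ with $\omega(0+)=0$. A real test function
$\phi(\bz_{1:T},\by_{1:T})$ is admissible if $|\phi|\le L$ and $\phi$ has modulus of
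continuity $\omega$ for $\|\cdot\|_*$.
\end{definition}

\begin{example}[Gradient methods]\label{ex:gd}
The Euclidean projection $\Pi$ onto $\Theta$ satisfies
\[\|\Pi\by-\Pi\by'\|_n^2\le n^{-1}\<\Pi\by-\Pi\by',\by-\by'\>\le2\|\by-\by'\|_*.\]
Suppose the labels are $\bz_0+\be$, where $\bz_0=(F(\bth_*;x_i))_{i\le n}$ for some
$\bth_*\in\Theta$ and $\be$ is a noise vector. We include $\bz_0$ by prepending an
iteration with $\bth_0=\bth_*$ and $\bv_0=0$. Let $\ell$ be a loss whose derivative
$\ell'$ in the first argument is bounded and Lipschitz on $\RR^2$. Then projected
gradient descent,
\begin{equation}\label{eq:gd}
\bv_t=\ell'(\bz_t,\bz_0+\be),\qquad\bth_{t+1}=\Pi(\bth_t-\eta\by_t),
\end{equation}
is admissible for any fixed $\eta$. Momentum, weight decay, and mini-batch masks can
be added. Randomness independent of the samples is handled by conditioning. More
generally, $g_t=\Pi\,g(\Pi\by_1,\ldots,\Pi\by_t)$ is admissible for every $g$ with
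bounded Euclidean Lipschitz constant. Admissible test functions include
$\|\bth_t-\bth_*\|_n$, $K(\bth_s,\bth_t)$, and the training and test errors for any
bounded Lipschitz loss.
\end{example}

\subsection{State evolution and universality}

\begin{definition}[State evolution]\label{def:se}
We define a sample process $(\bze_t,\bZ_t,\bV_t)$ and an independent parameter
process $(G_t,\bY_t,\bvt_t)$ by
\begin{align}
\bZ_t&=\bze_t+\sum_{s<t}b_{ts}\bV_s,&\bV_t&=f_t(\bZ_{1:t}),\label{eq:seZ}\\
\bY_t&=\sqrt n\,\nabla G_t(\bvt_t)+n\sum_{s\le t}a_{ts}\nabla_1K(\bvt_t,\bvt_s),
&\bvt_t&=g_{t-1}(\bY_{1:(t-1)}).\label{eq:seY}
\end{align}
Here $\bze_{1:t}\in\RR^{n\times t}$ has i.i.d.\ $\cN(0,\bOm)$ rows. The fields
$G_1,G_2,\ldots$ are centered and jointly Gaussian, with
$\EE G_r(\bth)G_s(\bth')=\bSi[r,s]K(\bth,\bth')$. The covariances are
\[\bOm[r,s]=\EE K(\bvt_r,\bvt_s),\qquad\bSi[r,s]=n^{-1}\EE\<\bV_r,\bV_s\>.\]
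The Onsager coefficients are any solutions of
\begin{equation}\label{eq:onsager}
\sum_{s<t}b_{ts}\bSi[s,r]=\frac{\EE G_r(\bvt_t)}{\sqrt n}\quad(r<t),\qquad
\sum_{s\le t}a_{ts}\bOm[s,r]=\frac{\EE\<\bze_r,\bV_t\>}{n}\quad(r\le t).
\end{equation}
\end{definition}

These objects are constructed in the order
$\bvt_t,\bze_t,b_{t\cdot},\bZ_t,\bV_t,G_t,a_{t\cdot},\bY_t$. Appendix \ref{app:gauss}
shows that \eqref{eq:onsager} always has solutions, and that the processes do not
depend on which are chosen.

Thus the parameters move under the gradients of $T$ Gaussian fields and a drift
determined by $K$. The training outputs are Gaussian test outputs shifted by a
memory of earlier loss derivatives. The size of this shift is set by the values
that $\bvt_t$ attains in the earlier fields. The two processes interact only through
$O(T^2)$ deterministic numbers.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:model}, the following are equivalent.
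\begin{enumerate}[(a)]
\item The model is pointwise Gaussian.
\item For every fixed $T\ge1$ and $\epsilon>0$, every admissible algorithm
\eqref{eq:alg}, and every admissible test function $\phi$, there is $c>0$ such that
for all large $n$,
\[\PP\Big[\big|\phi(\bz_{1:T},\by_{1:T})-\EE\phi(\bZ_{1:T},\bY_{1:T})\big|>\epsilon\Big]
\le e^{-cn}.\]
\end{enumerate}
\end{theorem}

In particular, two pointwise Gaussian models with the same kernel have the same
asymptotic dynamics. Since $f_t,g_t,\phi$ may vary arbitrarily with $n$, the
convergence in probability is uniform over all choices with given $L$ and $\omega$.

\subsection{Examples}

\begin{example}[Matrices and polynomial equations]
Fix $k\ge1$ and $\rho>0$, and let $p\asymp n$. Take
$F(\bth;x)=n^{-k/2}\<x,\bth^{\otimes k}\>$, where the tensor $x$ has independent,
centered, uniformly sub-Gaussian entries of variance 1. Let
$\Theta=\{\|\bth\|_n\le\rho,\ \|\bth\|_\infty\le R_n\}$ with $\log n\le R_n=o(\sqrt n)$.
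Then $X_u$ is linear in $x$. Its coefficient tensor is bounded and Lipschitz in $u$
in Frobenius norm, and has entries $o(1)$. So Assumption \ref{ass:model} holds, and
the model is pointwise Gaussian by Lindeberg's theorem.

For $k\ge2$, this is a non-Gaussian version of the random equations of
\cite{MontanariSubag,KamaliUrbani}. For $k=1$, the vector $\sqrt n\nabla G_t$ has
i.i.d.\ Gaussian entries and $n\nabla_1K(\bvt_t,\bvt_s)=\bvt_s$. Subtracting the sums
in \eqref{eq:seZ} and \eqref{eq:seY} then gives the usual state evolution of
asymmetric AMP. In this case admissibility takes the place of the approximability
condition of \cite{LWF}, whose results also cover unbounded non-linearities and
heavier tails.
\end{example}

\section{Universality for deep networks}\label{sec:net}

\subsection{Centered networks}

Fix a depth $D$ and $C^3$ activations $\sigma_1,\ldots,\sigma_D$ whose first three
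derivatives are bounded. Examples are tanh, softplus, and GELU. Let
$x\sim\cN(0,\Id_d)$, and write $\sC\bv=\bv-\EE\bv$ for centering over $x$. For
$\bW_l\in\RR^{d\times d}$ and $\bw_l\in\RR^d$, consider the network with centered
layers and a readout from each layer,
\begin{equation}\label{eq:net}
\bh_0=x,\qquad\bs_l=\bW_l\bh_{l-1},\qquad\bh_l=\sC\sigma_l(\bs_l),\qquad
F=\frac1{\sqrt d}\sum_{l=0}^D\<\bw_l,\bh_l\>.
\end{equation}
The back-propagated signals $\bc_l=\sqrt d\,\partial F/\partial\bh_l$ satisfy
$\bc_D=\bw_D$ and $\bc_{l-1}=\bw_{l-1}+\bW_l^\top(\sigma_l'(\bs_l)\odot\bc_l)$. We use
their means $\bmm_l=\EE\bc_l$ as coordinates for the readouts. Given the matrices,
this is a triangular linear bijection: $\bw_D=\bmm_D$, and
\begin{equation}\label{eq:back}
\bw_{l-1}=\bmm_{l-1}-\bW_l^\top\EE[\sigma_l'(\bs_l)\odot\bc_l],\qquad
\bc_{l-1}=\bmm_{l-1}+\bW_l^\top\sC\big(\sigma_l'(\bs_l)\odot\bc_l\big).
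\end{equation}
For a fixed $\rho\ge1$, the parameter and the parameter set are
\begin{equation}\label{eq:param}
\bth=\sqrt d\,(\bW_1,\ldots,\bW_D,\bmm_0,\ldots,\bmm_D),\qquad
\Theta=\{\bth:\|\bW_l\|_\op\le\rho,\ \|\bmm_l\|_\infty\le\rho\text{ for all }l\}.
\end{equation}

\begin{theorem}\label{thm:net}
Suppose $cd^2\le n\le Cd^2$. The network \eqref{eq:net}--\eqref{eq:param} satisfies
Assumption \ref{ass:model} and is pointwise Gaussian. Consequently, every admissible
algorithm applied to it follows the state evolution of Definition \ref{def:se}, in
the sense of Theorem \ref{thm:main}(b).
\end{theorem}

The initialization and the teacher $\bth_*$ may be any points of $\Theta$. They need
not be random or have generic singular vectors. Unequal widths are obtained by
freezing blocks of weights at zero. Freezing the first few layers gives inputs that
are correlated, or are produced by a generative network.

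Here $\Pi$ clips the singular values of each $\bW_l$ and the entries of each
$\bmm_l$. Besides \eqref{eq:gd}, the theorem covers
$\bth_{t+1}=\bth_t-\eta\,\Pi(\by_t/\kappa)$ for fixed $\kappa>0$, which is a
regularized form of the orthogonalized step of Muon \cite{Muon}. If $T\eta<1$ and
$\bth_1\in(1-T\eta)\Theta$, these iterates stay in $\Theta$ with no projection of the
weights.

\begin{remark}[Why the network is centered]
The gradient of $F$ in the block $\sqrt d\,\bW_l$ contains the term
$d^{-1}(\sigma_l'(\bs_l)\odot\bc_l)\bh_{l-1}^\top$. If either factor has a mean of
norm $\asymp\sqrt d$, then a rank-one change of $\bW_l$ with bounded norm can change
$F$ by order one, which violates Assumption \ref{ass:model}(3). Centering and the
coordinates $\bmm_l$ remove these stiff directions. Similar transformations were
proposed to speed up training in \cite{Schraudolph,RVL}.
\end{remark}

\begin{example}[Networks that need no reparametrization]
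Let $\sigma_1,\ldots,\sigma_{D-1}$ be odd and $\sigma_D$ even, such as $\tanh$ and
$\log\cosh$, and freeze $\bmm_0=\cdots=\bmm_{D-1}=0$. Every
$\sigma_l'(\bs_l)\odot\bc_l$ is then odd in $x$, so $\bw_l=0$ for $l<D$. Centering has
no effect below the top layer. Hence $F$ is the ordinary feed-forward network
\[d^{-1/2}\big\<\bw_D,\ \sigma_D(\bW_D\,\sigma_{D-1}(\cdots\sigma_1(\bW_1x)))\big\>\]
in its usual coordinates, minus its mean. One may subtract the sample mean instead.
With $\mathbf H=\Id-\mathbf 1\mathbf 1^\top/n$, this corresponds to the admissible
non-separable rule $\bv_t=\mathbf H\ell'(\mathbf H\bz_t,\bz_0+\be)$.
\end{example}

\subsection{Estimating the test error}

By \eqref{eq:seZ}, training outputs behave like test outputs once the memory term is
removed. The coefficients $b_{ts}$ are complicated for a deep network, but they can be
learned by instrumental-variable regression. Fix $\kappa>0$, let $\bep_t$ be
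independent uniform vectors in $\{\pm1\}^n$, and run \eqref{eq:gd} with
\[\bv_t=\ell'(\bz_t,\bz_0+\be)+\kappa\bep_t.\]
Suppose the entries of $\be$ are i.i.d.\ copies of a variable $e$ with a fixed law,
independent of everything else. Define
\begin{equation}\label{eq:iv}
\hat\bz_t=\bz_t-\bv_{1:(t-1)}\big(\bep_{1:(t-1)}^\top\bv_{1:(t-1)}\big)^{-1}
\bep_{1:(t-1)}^\top\bz_t.
\end{equation}

\begin{corollary}\label{cor:test}
Consider any pointwise Gaussian model satisfying Assumption \ref{ass:model}, such as
that of Theorem \ref{thm:net}. For each fixed $t$ and bounded Lipschitz
$\psi:\RR^2\to\RR$, in probability,
\[\frac1n\sum_{i=1}^n\psi\big(\hat\bz_t[i],\bz_0[i]+\be[i]\big)
-\EE_{x,e}\,\psi\big(F(\bth_t;x),F(\bth_*;x)+e\big)\to0.\]
\end{corollary}

Estimates of test error along a trajectory are known for regression and for networks
of bounded width \cite{TanBellec,HanXu,HanImaizumi}. See also \cite{Lovig}. The use of
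random probes to measure a response is familiar from Monte Carlo SURE \cite{RBU}.

\section{Proof ideas}\label{sec:ideas}

We state the three steps in the proof of Theorem \ref{thm:main} and then combine
them. Assumption \ref{ass:model} is in force throughout.

\subsection{Stability}

Call $(\bz_{1:T},\by_{1:T})$ an {\bf $\iota$-trajectory} if, with $\bv_t$ and $\bth_t$
defined from it as in \eqref{eq:alg}, the equations for $\bz_t$ and $\by_t$ in
\eqref{eq:alg} hold up to errors of $\|\cdot\|_*$-norm at most $\iota$.

\begin{lemma}\label{lem:stable}
Consider an admissible algorithm. For each $\epsilon>0$ there is $\iota>0$ such that,
w.e.h.p., every $\iota$-trajectory is within $\epsilon$ of the exact trajectory in
$\|\cdot\|_*$.
\end{lemma}

The proof, in Appendix \ref{app:stable}, is by chaining. Because we use the norms
$\|\cdot\|_*$, no uniform operator norm bound on the Jacobian is needed.

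\subsection{State evolution for the Gaussian model}

\begin{proposition}\label{prop:gauss}
Theorem \ref{thm:main}(b) holds for the Gaussian model.
\end{proposition}

In Appendix \ref{app:gauss}, we run the state evolution first and then build $n$
independent Gaussian fields for which it is an approximate trajectory. This reverses
the conditioning argument of \cite{Bolthausen,BM}, in the manner of \cite{Lu}. A
related representation of training dynamics is given in \cite{Panahi}.

\subsection{Comparison of trajectory densities}

Define a norm on $\RR^p$ and its smoothing by
\[N(\bw)=\sup_{\bla\in\Theta}\<\bla,\bw\>,\qquad
U(\bw)=\EE N(\bw+\bxi),\quad\bxi\sim\cN(0,\Id_p).\]
The {\bf $\delta$-noisy algorithm} adds $\delta\bep_t$ to $\bz_t$ and $\delta\bw_t$ to
$\by_t$ in \eqref{eq:alg}. Here $\bep_t$ and $\bw_t$ are independent noise vectors with
densities proportional to $e^{-\|\bep\|_1}$ and $e^{-U(\bw)}$. The latter is a smoothed
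form of the $K$-norm mechanism from differential privacy \cite{HardtTalwar}.

\begin{theorem}\label{thm:density}
Suppose the model is pointwise Gaussian, and fix $T$ and $\delta>0$. Let $f_t,g_t$ be
any measurable maps with values in $[-L,L]^n$ and $\Theta$. Let $\pi$ and $\pi^G$ be the
Lebesgue densities of the $\delta$-noisy trajectory in the given model and in the
Gaussian model. Then $\sup|\log\pi-\log\pi^G|=o(n)$, uniformly in $f_t,g_t$.
\end{theorem}

Two observations drive the proof in Appendix \ref{app:density}. First, once the density
is evaluated at a given trajectory, all $\bth_t$ and $\bv_t$ are fixed. So the samples
can be replaced one at a time without tracking the response of the algorithm. Second,
$\nabla U$ always lies in $\Theta$. We will see that each sample therefore enters
essentially through finitely many variables $X_u$, to which the central limit theorem
applies. Gaussian noise would not have this property.

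\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (a). We have $N\le U\le N+L^2n$ by Jensen's inequality and the triangle
inequality. Homogeneity of $N$ then gives $\EE e^{N(\bw_t)/2}\le2^pe^{L^2n}$. Also
$\EE e^{\|\bep_t\|_1/2}=2^n$. So the $\delta$-noisy trajectory is a $C\delta$-trajectory
w.e.h.p. By Lemma \ref{lem:stable}, we can fix $\delta$ so that in both models the noisy
and exact values of $\phi$ differ by at most $\epsilon/3$ w.e.h.p.

By Proposition \ref{prop:gauss}, the set of trajectories with
$|\phi-\EE\phi(\bZ_{1:T},\bY_{1:T})|>2\epsilon/3$ has mass at most $e^{-cn}$ under
$\pi^G$. By Theorem \ref{thm:density}, its mass under $\pi$ is at most $e^{-cn+o(n)}$.
Removing the noise gives (b).

Assume (b), and take any sequences $\bth_1,\ldots,\bth_k\in\Theta$ and
$\psi:\RR^k\to[-1,1]$ with Lipschitz constant 1. Let $g_{t-1}\equiv\bth_t$, $f_t\equiv0$,
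and $\phi=n^{-1}\sum_i\psi(\bz_{1:k}[i])$. Taking expectations in (b) gives
$\EE\psi((F(\bth_j;x))_j)-\EE\psi((G(\bth_j))_j)\to0$, which is (a).
\end{proof}

\appendix

\section{Stability of the iterations}\label{app:stable}

\begin{lemma}\label{lem:chain}
Let $\mathsf d$ be a random continuous pseudometric on $\Theta^2$. Suppose
$\PP[\mathsf d(u,u')>C_0s\|u-u'\|_n^\gamma]\le e^{-ns}$ for all $u,u'$ and $s\ge1$. Then
for a constant $C$ and all $s\ge1$,
\[\PP\big[\mathsf d(u,u')\le Cs\|u-u'\|_n^{\gamma/2}\text{ for all }u,u'\big]\ge1-e^{-ns}.\]
\end{lemma}
\begin{proof}
For $j\ge0$, let $N_j\subset\Theta^2$ be a net of mesh $r_j=4L2^{-j}$ for $\|\cdot\|_n$.
Since $p\le Ln$, we can take $\log|N_j|\le C_1n(j+1)$. For a large constant $C_2$, a union
bound shows that with probability at least $1-e^{-ns}$,
\[\mathsf d(u,u')\le C_2(j+1)s\|u-u'\|_n^\gamma\quad
\text{for all $j$ and all }u,u'\in N_j\cup N_{j+1}.\]
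If $r_{j+1}<\|u-u'\|_n\le r_j$, join $u$ and $u'$ through their nearest points in
$N_j,N_{j+1},\ldots$ This gives
$\mathsf d(u,u')\le Cs\sum_{k\ge j}(k+1)r_k^\gamma\le C's\,r_{j+1}^{\gamma/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stable}]
Let $\mathsf d(u,u')=n^{-1}\sum_i|X_u(x_i)-X_{u'}(x_i)|$. By Assumption
\ref{ass:model}(3) and Markov's inequality, it exceeds $2Ls\|u-u'\|_n^\gamma$ with
probability at most $2^ne^{-2ns}$. Lemma \ref{lem:chain} gives, w.e.h.p.,
\begin{equation}\label{eq:holder}
\mathsf d(u,u')\le C\|u-u'\|_n^{\gamma/2}\quad\text{for all }u,u'.
\end{equation}
Next we claim that for each $\epsilon>0$ there is a constant $M$ such that, w.e.h.p.,
\begin{equation}\label{eq:ui}
\sup_u\frac1n\sum_{i=1}^n(|X_u(x_i)|-M)_+\le2\epsilon.
\end{equation}
By \eqref{eq:holder}, it suffices to prove the bound $\epsilon$ on a net of size
$e^{C_\epsilon n}$. Put $s=(C_\epsilon+2)/\epsilon$. By Assumption \ref{ass:model}(2), we
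can choose $M$ so that $\EE e^{s(|X_u|-M)_+}\le1+e^{-sM}\EE e^{s|X_u|}\le2$. The bound then
fails somewhere on the net with probability at most
$e^{C_\epsilon n}2^ne^{-s\epsilon n}\le e^{-n}$.

Take $\bth,\bth'\in\Theta$ and $\bv,\bv'\in[-L,L]^n$. On these events, the corresponding
forward passes differ in $\|\cdot\|_*$ by at most $C\|\bth-\bth'\|_n^{\gamma/2}$. Since
$\<\bla,\nabla F(\bth;x)\>=X_{(\bth,\bla)}-X_{(\bth,0)}$, the backward passes differ by at
most
\[C\|\bth-\bth'\|_n^{\gamma/2}+2M\|\bv-\bv'\|_n+8L\epsilon.\]
So for each of the $4T$ maps in \eqref{eq:alg}, any fixed tolerance on the output is met
w.e.h.p.\ by some fixed tolerance on the input. Choose these tolerances from the last map
back to the first, allowing half of each for the error $\iota$. This proves the lemma.
\end{proof}

\section{State evolution for the Gaussian model}\label{app:gauss}

Let $\cH_0$ be the linear span of $\{X_u\}$, and let $\cH$ be its closure in $L^2$, which
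is separable. Put $\Phi(\bth)=F(\bth;\cdot)$ and
$\partial_{\bla}\Phi(\bth)=\<\bla,\nabla F(\bth;\cdot)\>$. For $\bth,\bla\in\Theta$, these
are bounded in $\cH$ and $\gamma$-H\"older in $\bth$.

An isonormal process on $\cH$ is $\Gamma(h)=\sum_k\gamma_k\<h,h_k\>$, for an orthonormal
basis $(h_k)$ and i.i.d.\ $\cN(0,1)$ coordinates $\gamma_k$. By the It\^o--Nisio theorem
\cite{ItoNisio}, this series converges uniformly over $h=X_u$ almost surely. So $\Gamma$
is a linear functional on $\cH_0$, and we may take $G=\Gamma\circ\Phi$. Define
\[S(\Gamma)=\frac1{\sqrt n}\Big(\sup_u|\Gamma(X_u)|+
\sup_{u\ne u'}\frac{|\Gamma(X_u-X_{u'})|}{\|u-u'\|_n^{\gamma/2}}\Big).\]
Lemma \ref{lem:chain} and a Gaussian tail bound at $u=0$ give
\begin{equation}\label{eq:S}
S(\Gamma)\le C\ \text{ w.e.h.p.},\qquad\EE S(\Gamma)^2\le C.
\end{equation}

\subsection{A regularized state evolution}

The coefficients in \eqref{eq:onsager} can be large when $\bOm$ or $\bSi$ is nearly
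singular. We avoid this by describing the Onsager terms as adjoints, a point of view also
taken in \cite{YangLittwin}.

Take two independent probability spaces. The first is generated by i.i.d.\ vectors
$\bxi^{(j)}\sim\cN(0,\Id_n)$, and the second by i.i.d.\ isonormal processes
$\Gamma^{(j)}$, for $j\ge1$. Let $\cA$ be the Hilbert space of square-integrable
$\RR^n$-valued variables on the first, with inner product $n^{-1}\EE\<\cdot,\cdot\>$. Let
$\cB$ be the space of square-integrable $\cH$-valued variables on the second. Fix
orthonormal bases $(A_j)$ of $\cA$ and $(B_j)$ of $\cB$, and set
\[\bxi[B]=\sum_j\<B,B_j\>_\cB\,\bxi^{(j)},\qquad
\Gamma[A]=\sum_j\<A,A_j\>_\cA\,\Gamma^{(j)}.\]
Both maps are linear and send orthogonal arguments to independent Gaussians. The map
$\bxi[\cdot]:\cB\to\cA$ is an isometry, and we let $\sA$ be its adjoint. For a
$\Theta$-valued variable $\bvt$ on the second space, define $\sB(\bvt)\in\cA$ by
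\[\<\sB(\bvt),A\>_\cA=n^{-1/2}\,\EE\,\Gamma[A](\Phi(\bvt))\quad\text{for all }A\in\cA.\]
By \eqref{eq:S} and Cauchy--Schwarz,
\begin{equation}\label{eq:B}
\|\sB(\bvt)\|_\cA\le C,\qquad
\|\sB(\bvt)-\sB(\bvt')\|_\cA\le C\big(\EE\|\bvt-\bvt'\|_n^\gamma\big)^{1/2}.
\end{equation}

For $\tau\ge0$, define a recursion by $\bvt_t=g_{t-1}(\bY_{1:(t-1)})$,
$\Phi_t=\Phi(\bvt_t)$, $\bV_t=f_t(\bZ_{1:t})$, and
\begin{equation}\label{eq:tause}
\bZ_t=\bxi[\tilde\Phi_t]+\sB(\bvt_t),\qquad
\frac{\<\bla,\bY_t\>}n=\frac{\Gamma[\tilde\bV_t](h)}{\sqrt n}+\<\sA\bV_t,h\>_\cH
\quad\text{for }h=\partial_{\bla}\Phi(\bvt_t).
\end{equation}
The tildes denote rounding. If $\Phi_t$ is at $\cB$-distance more than $\tau$ from
$\spn(\tilde\Phi_s:s<t)$, set $\tilde\Phi_t=\Phi_t$ and put $t$ in the index set $I$.
Otherwise let $\tilde\Phi_t$ be the projection of $\Phi_t$ on that span. Define
$\tilde\bV_t$ and an index set $J$ in the same way in $\cA$.

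We claim, by induction, that $\bvt_t$ is a function of $(\Gamma[\tilde\bV_s])_{s<t}$, that
$\bV_t$ is a function of $(\bxi[\tilde\Phi_s])_{s\le t}$, and that
\begin{equation}\label{eq:span}
\sB(\bvt_t)\in\spn(\tilde\bV_s:s<t),\qquad\sA\bV_t\in\spn(\tilde\Phi_s:s\le t).
\end{equation}
Indeed, if $A$ is orthogonal to the first span, then $\Gamma[A]$ is independent of
$\bvt_t$, so $\<\sB(\bvt_t),A\>_\cA=0$. This gives the first inclusion and the claim for
$\bV_t$. The same argument gives the second inclusion and the claim for $\bvt_{t+1}$.

For $\tau=0$ the rounding does nothing. Set $\bze_t=\bxi[\Phi_t]$ and
$G_t=\Gamma[\bV_t]\circ\Phi$. The equations \eqref{eq:onsager} are then the normal
equations for $\sB(\bvt_t)=\sum_sb_{ts}\bV_s$ and $\sA\bV_t=\sum_sa_{ts}\Phi_s$. So
Definition \ref{def:se} is well posed and agrees with \eqref{eq:tause} at $\tau=0$.

\begin{lemma}\label{lem:tau}
Marking the value of $\tau$ by a superscript, for each $t$,
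\[\lim_{\tau\to0}\limsup_{n\to\infty}
\EE\big[\|\bZ_t^\tau-\bZ_t^0\|_n+\|\bY_t^\tau-\bY_t^0\|_*\big]=0.\]
\end{lemma}
\begin{proof}
Call a quantity small if it vanishes in this double limit, and assume the claim before time
$t$. By admissibility, the bounded variable $R=\|\bvt_t^\tau-\bvt_t^0\|_n$ has small moments
of every positive order. Hence
$\|\tilde\Phi_t^\tau-\Phi_t^0\|_\cB\le\tau+C(\EE R^{2\gamma})^{1/2}$ is small. By
\eqref{eq:B}, $\|\bZ_t^\tau-\bZ_t^0\|_\cA$ is small, and so is $\|\bV_t^\tau-\bV_t^0\|_\cA$
by admissibility. Finally,
\[\|\bY_t^\tau-\bY_t^0\|_*\le2S(\Gamma[\tilde\bV_t^\tau-\bV_t^0])
+2S(\Gamma[\bV_t^0])R^{\gamma/2}+C\|\sA(\bV_t^\tau-\bV_t^0)\|_\cH
+C\|\sA\bV_t^0\|_\cH R^\gamma.\]
Each term has small mean, since $\EE S(\Gamma[A])^2\le C\|A\|_\cA^2$ and $\sA$ is a
contraction.
\end{proof}

\subsection{Concentration}

Now fix $\tau>0$. Let $(\bar e_s)_{s\in I}$ and $(\bar\bo_s)_{s\in J}$ be the Gram--Schmidt
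orthonormalizations of $(\Phi_s)_{s\in I}$ in $\cB$ and of $(\bV_s)_{s\in J}$ in $\cA$. They
are linear combinations of $\Phi_{1:s}$ and $\bV_{1:s}$ respectively, with deterministic
coefficients bounded in terms of $\tau$. The vectors $\bxi_s=\bxi[\bar e_s]$ and processes
$\Gamma_s=\Gamma[\bar\bo_s]$ are independent and standard. By \eqref{eq:span}, the recursion
\eqref{eq:tause} reads
\begin{equation}\label{eq:explicit}
\begin{aligned}
\bZ_t&=\sum_{s\in I,\,s\le t}\EE\<\bar e_s,\Phi_t\>\;\bxi_s
+\sum_{s\in J}\frac{\EE\Gamma_s(\Phi_t)}{\sqrt n}\,\bar\bo_s,\\
\frac{\<\bla,\bY_t\>}n&=\sum_{s\in J,\,s\le t}\frac{\EE\<\bar\bo_s,\bV_t\>}n\,
\frac{\Gamma_s(h)}{\sqrt n}+\sum_{s\in I}\frac{\EE\<\bxi_s,\bV_t\>}n\,\<\bar e_s,h\>,
\end{aligned}
\end{equation}
with $h=\partial_{\bla}\Phi(\bvt_t)$. All four families of coefficients are bounded
independently of $\tau$. In the second sums, the coefficients vanish for $s\ge t$ and for
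$s>t$ respectively. In the first sums, the omitted coefficients with $s>t$ are at most $\tau$
in magnitude.

\begin{lemma}\label{lem:conc}
Fix $\tau,\epsilon>0$. Each of
\[\phi(\bZ_{1:T},\bY_{1:T}),\quad\<\Phi_s,\Phi_t\>_\cH,\quad n^{-1}\<\bV_s,\bV_t\>,\quad
n^{-1}\<\bxi_s,\bV_t\>,\quad n^{-1/2}\Gamma_s(\Phi_t)\]
is within $\epsilon$ of its mean w.e.h.p.
\end{lemma}
\begin{proof}
Regard one of these variables, say $Q$, as a function of the Gaussian coordinates of
$(\bxi_s,\Gamma_s)$ through \eqref{eq:explicit}. Let $E$ be the event that $\|\bxi_s\|_n\le2$
and $S(\Gamma_s)\le C$ for all $s$. Shift a point of $E$ by a vector of $\ell_2$-norm at most
$\iota\sqrt n$. This changes $\bxi_s$ by at most $\iota$ in $\|\cdot\|_n$, and changes
$n^{-1/2}\Gamma_s(X_u)$ by at most $C\iota$ for all $u$.

Now induct on $t$ in \eqref{eq:explicit}, using admissibility, the bound on $S(\Gamma_s)$, and
the H\"older continuity of $\Phi$ and $\partial_{\bla}\Phi$. The changes of
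$\bZ_t,\bV_t,\bvt_t$ in $\|\cdot\|_n$, and of $\bY_t$ in $\|\cdot\|_*$, tend to 0 with $\iota$,
uniformly in $n$. So for a small fixed $\iota$, the shift changes $Q$ by at most $\epsilon/2$.

Let $m$ be a median of $Q$. Both $E\cap\{Q\le m\}$ and $E\cap\{Q\ge m\}$ have probability at
least $1/4$. Lemma \ref{lem:tools}(a) gives $|Q-m|\le\epsilon/2$ w.e.h.p. Since $\epsilon$ is
arbitrary and $\EE Q^2\le C$, also $\EE Q-m\to0$.
\end{proof}

\subsection{Constructing the Gaussian data}

\begin{lemma}\label{lem:plant}
For each small fixed $\tau>0$, the recursion \eqref{eq:tause} can be coupled with the Gaussian
model so that $(\bZ_{1:T},\bY_{1:T})$ is a $C\tau$-trajectory of that model w.e.h.p. Here $C$
does not depend on $\tau$.
\end{lemma}
\begin{proof}
For each realization, apply Gram--Schmidt to $(\bar e_s)$ in $\cH$ and to $(\bar\bo_s)$ in
$\RR^n$. Call the results $e_s$ and $\bo_s$, with the value 0 when a residual vanishes. Let
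$\sP_t$ and $\sQ_t$ project on the orthogonal complements of $\{e_s:s\le t\}$ and
$\{\bo_s:s\le t\}$. Let $\bG'$ be a vector of $n$ further independent isonormal processes. For
$h\in\cH_0$, define
\begin{equation}\label{eq:plant}
\bG(h)=\sum_{s\in I}\<e_s,h\>\,\sQ_{s-1}\bxi_s+\sum_{r\in J}\Gamma_r(\sP_rh)\,\bo_r
+\sQ_T\bG'(\sP_Th)\in\RR^n.
\end{equation}

Reveal the variables in the order $\bxi_1,\Gamma_1,\bxi_2,\Gamma_2,\ldots,\bG'$, skipping absent
indices. Given the past, the successive terms of \eqref{eq:plant} are isonormal on the subspaces
\[\sQ_{s-1}\RR^n\otimes e_s,\qquad\bo_r\otimes\sP_r\cH,\qquad\sQ_T\RR^n\otimes\sP_T\cH,\]
each of which is determined by the past. These subspaces form an orthogonal decomposition of
$\RR^n\otimes\cH$. So the pairing of $\bG$ with a fixed $k\in\RR^n\otimes\cH_0$ is a sum of
conditionally centered Gaussians, whose conditional variances add up to $\|k\|^2$. Successive
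conditioning gives $\EE\exp(\mathrm i\<\bG,k\>+\|k\|^2/2)=1$. Hence the coordinates of $\bG$ are
independent isonormal processes, and $\bG\circ\Phi$ realizes the Gaussian model.

Expanding the projections gives
\begin{equation}\label{eq:expand}
\bG(h)=\sum_{s\in I}\<e_s,h\>\bxi_s+\sum_{r\in J}\Gamma_r(h)\bo_r
-\sum_{r\in J,\,s\in I}\nu_{rs}\<e_s,h\>\bo_r+\sQ_T\bG'(\sP_Th),
\end{equation}
where $\nu_{rs}=\<\bo_r,\bxi_s\>$ for $r<s$ and $\nu_{rs}=\Gamma_r(e_s)$ for $r\ge s$. Each
$\nu_{rs}$ is conditionally $\cN(0,1)$ or zero, so $|\nu_{rs}|\le\tau\sqrt n$ w.e.h.p.

By Lemma \ref{lem:conc}, the following also hold w.e.h.p. The variables whose means are the
coefficients in \eqref{eq:explicit} are within $\tau$ of those means. The Gram matrices of
$(\bar e_s)$ and $(n^{-1/2}\bar\bo_s)$ are within $\tau$ of the identity, so
\[\|e_s-\bar e_s\|_\cH\le C\tau,\qquad\|\sqrt n\,\bo_s-\bar\bo_s\|_n\le C\tau.\]
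Moreover $\|\sP_T\Phi_t\|_\cH\le\|\Phi_t-\tilde\Phi_t\|_\cH\le2\tau$, and likewise
$\|\sQ_T\bV_t\|_n\le2\tau$.

Set $h=\Phi_t$ in \eqref{eq:expand}. The first two sums match $\bZ_t$ in \eqref{eq:explicit} up to
$C\tau$ in $\|\cdot\|_n$, and the third has norm at most $C\tau$. Since $\bG'$ is independent of
$\sP_T\Phi_t$, the last term has norm at most $4\tau$ w.e.h.p. Thus
$\|\bG(\Phi_t)-\bZ_t\|_*\le C\tau$.

Next set $h=\partial_{\bla}\Phi(\bvt_t)$ and pair \eqref{eq:expand} with $\bV_t/n$. By \eqref{eq:S},
the first two sums match $\<\bla,\bY_t\>/n$ up to $C\tau$, uniformly in $\bla\in\Theta$, and the
third contributes at most $C\tau$. The last term equals
$\|\sQ_T\bV_t\|_n\,n^{-1/2}\Gamma'(\sP_Th)$, where $\Gamma'$ is isonormal given
$(\bxi_s,\Gamma_s)$. By \eqref{eq:S},
$\Gamma'(\sP_Th)=\Gamma'(h)-\sum_s\<e_s,h\>\Gamma'(e_s)$ is at most $C\sqrt n$ in magnitude for all
$\bla$, w.e.h.p. So the backward pass at $(\bvt_t,\bV_t)$ is within $C\tau$ of $\bY_t$ in
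$\|\cdot\|_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
Take $\tau$ small. By Lemmas \ref{lem:plant} and \ref{lem:stable}, the value of $\phi$ on the exact
trajectory is within $\epsilon/3$ of $\phi(\bZ^\tau,\bY^\tau)$ w.e.h.p. By Lemma \ref{lem:conc},
this is within $\epsilon/3$ of its mean w.e.h.p. By Lemma \ref{lem:tau}, that mean is within
$\epsilon/3$ of $\EE\phi(\bZ^0,\bY^0)$.
\end{proof}

\section{Comparison of trajectory densities}\label{app:density}

We first extend the central limit theorem to derivatives. For $\iota\in(0,1)$ and
$\bth,\bla\in\Theta$,
\[\frac{\Phi((1-\iota)\bth+\iota\bla)-\Phi((1-\iota)\bth)}\iota
=\int_0^1\partial_{\bla}\Phi\big((1-\iota)\bth+s\iota\bla\big)\,ds.\]
All arguments lie in $\Theta$. The right side is within $C\iota^\gamma$ of
$\partial_{\bla}\Phi(\bth)$ in $L^2$, and the same holds in the Gaussian model. Letting
$n\to\infty$ and then $\iota\to0$ shows that a pointwise Gaussian model satisfies, for each fixed $k$,
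\begin{equation}\label{eq:jetclt}
\sup_{u_1,\ldots,u_k}d_\BL\big((X_{u_j})_{j\le k},(\Gamma(X_{u_j}))_{j\le k}\big)\to0.
\end{equation}

\begin{lemma}\label{lem:swap}
Suppose the model is pointwise Gaussian, and fix $T,\delta$. For $\bth_t\in\Theta$, $|v_t|\le L$,
$z_t\in\RR$, and $\bw_t\in\RR^p$, put $\Psi_t=\delta^{-1}v_t\nabla F(\bth_t;x)$ and
\[\Delta=\sum_{t=1}^T\frac{|z_t|-|z_t-F(\bth_t;x)|}\delta
+\sum_{t=1}^T\big[U(\bw_t)-U(\bw_t-\Psi_t)\big].\]
Define $\Delta^G$ in the same way with $G$ in place of $F(\,\cdot\,;x)$. Then
$\EE e^\Delta/\EE e^{\Delta^G}\to1$, uniformly over all $\bth_t,v_t,z_t,\bw_t$.
\end{lemma}
\begin{proof}
Take an arbitrary sequence of these parameters. The norm $N$ is differentiable almost everywhere, with
$\nabla N\in\Theta$. Hence $U$ is smooth and convex, with $\nabla U\in\Theta$. By convexity,
\[\Delta\le\sum_t\big(\delta^{-1}|F(\bth_t;x)|+\<\nabla U(\bw_t),\Psi_t\>\big).\]
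So $\EE e^{2\Delta}\le C$ by H\"older's inequality and Assumption \ref{ass:model}(2), and likewise for
$\Delta^G$. It now suffices to show that $\Delta,\Delta^G$ are tight and $d_\BL(\Delta,\Delta^G)\to0$.
For then $\EE e^\Delta-\EE e^{\Delta^G}\to0$, and both means are bounded away from zero.

Consider one value of $t$ and drop the index. The formula for a shifted Gaussian density gives
\[\nabla U(\bw-s\Psi)=\EE_{\bxi}\big[\nabla N(\bw+\bxi)\,
e^{-s\<\bxi,\Psi\>-s^2\|\Psi\|_2^2/2}\big].\]
Put $\chi(a,b,r)=a\int_0^1e^{-sb-s^2r/2}\,ds$. Let $\bxi_1,\ldots,\bxi_k$ be independent standard
Gaussian vectors, and put $\bla_j=\nabla N(\bw+\bxi_j)\in\Theta$. Integrating over $s$ gives
\begin{equation}\label{eq:cm}
U(\bw)-U(\bw-\Psi)=\EE_{\bxi_1}\chi\big(\<\bla_1,\Psi\>,\<\bxi_1,\Psi\>,\|\Psi\|_2^2\big).
\end{equation}
We approximate this by the Monte Carlo average
\begin{equation}\label{eq:mc}
\frac1k\sum_{j=1}^k\chi\big(\<\bla_j,\Psi\>,\<\bxi_j,\Psi\>,\hat r\big),\qquad
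\hat r=\frac1k\sum_{j=1}^k\<\bxi_j,\Psi\>^2.
\end{equation}

The variable $\EE_{\bxi_1}\<\bla_1,\Psi\>^4$ has bounded mean by Assumption \ref{ass:model}(2). Also
$\<\bxi_1,\Psi\>$ is tight by Assumption \ref{ass:model}(1--2). It has the law of $\|\Psi\|_2$ times an
independent standard Gaussian, so $\|\Psi\|_2$ is tight.

Condition on any $\Psi$ for which $\EE_{\bxi_1}\<\bla_1,\Psi\>^4$ and $\|\Psi\|_2$ are at most $M$. For
$r\ge0$, both $|\chi|$ and $|\partial_r\chi|$ are at most $|a|e^{|b|}$. The variable
$|\<\bla_1,\Psi\>|e^{|\<\bxi_1,\Psi\>|}$ has conditional second moment at most $C_M$, and $\hat r$ has
conditional mean $\|\Psi\|_2^2$ and variance at most $2M^4/k$. So the conditional mean absolute
difference between \eqref{eq:cm} and \eqref{eq:mc} is at most $C_M/\sqrt k$.

Let $\Delta_k$ be the result of making this replacement in $\Delta$ for every $t$. We have shown that,
for each $\epsilon>0$,
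\[\lim_{k\to\infty}\limsup_{n\to\infty}\PP[|\Delta-\Delta_k|>\epsilon]=0,\]
and the same holds for $\Delta^G$.

Now fix $k$ and condition on the $\bxi_j$. With probability tending to one they all lie in $L\Theta$.
In that case $F(\bth_t;x)$, $\<\bla_j,\Psi_t\>$, and $\<\bxi_j,\Psi_t\>$ are linear combinations, with
bounded coefficients, of a fixed number of variables $X_u$. As a function of these variables,
$\Delta_k$ is bounded and Lipschitz on compact sets, uniformly in all parameters. So
$\Delta_k,\Delta_k^G$ are tight, and \eqref{eq:jetclt} gives $d_\BL(\Delta_k,\Delta_k^G)\to0$. Letting
$k\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Fix a point $(\bz_{1:T},\by_{1:T})$. It determines $\bth_t=g_{t-1}(\by_{1:(t-1)})$ and
$\bv_t=f_t(\bz_{1:t})$. Write $F_i=F(\,\cdot\,;x_i)$. Given the data, the density of the noisy
trajectory is the product of the successive noise densities. Averaging over the data gives
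\[\pi(\bz,\by)=c_n\,\EE\exp\bigg(-\sum_{t,i}\frac{|\bz_t[i]-F_i(\bth_t)|}\delta
-\sum_tU\Big(\frac{\by_t-\sum_i\bv_t[i]\nabla F_i(\bth_t)}\delta\Big)\bigg),\]
where $c_n$ does not depend on the model.

Replace $F_1,\ldots,F_n$ by independent copies of $G$, one at a time. At step $i$, condition on the
other $n-1$ functions. The integrand is a positive factor not involving $F_i$, multiplied by the
variable $e^\Delta$ of Lemma \ref{lem:swap} with
\[z_t=\bz_t[i],\qquad v_t=\bv_t[i],\qquad
\bw_t=\delta^{-1}\Big(\by_t-\sum_{j\ne i}\bv_t[j]\nabla F_j(\bth_t)\Big).\]
So each replacement changes the expectation by a factor $1+o(1)$, uniformly. There are $n$
replacements.
\end{proof}

\section{Verification for deep networks}\label{app:net}

We prove Theorem \ref{thm:net}. Assumption \ref{ass:model}(1) holds because $p$ and
$\sup_\Theta\|\bth\|_2^2$ are $O(d^2)$, and because a standard Gaussian $d\times d$ matrix has operator
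norm at most $3\sqrt d$ with probability tending to one.

Write $\bla=\sqrt d\,(\dot\bW_l,\dot\bmm_l)$, and let a dot denote the derivative in this direction.
All derivatives below grow polynomially in $x$, so they commute with $\EE$. From \eqref{eq:net} and
\eqref{eq:back}, we have $\dot\bh_0=0$, $\dot\bc_D=\dot\bmm_D$, and
\begin{equation}\label{eq:dots}
\begin{gathered}
\dot\bs_l=\dot\bW_l\bh_{l-1}+\bW_l\dot\bh_{l-1},\qquad
\dot\bh_l=\sC\big(\sigma_l'(\bs_l)\odot\dot\bs_l\big),\\
\dot\bc_{l-1}=\dot\bmm_{l-1}+\dot\bW_l^\top\sC\big(\sigma_l'(\bs_l)\odot\bc_l\big)
+\bW_l^\top\sC\big(\sigma_l''(\bs_l)\odot\dot\bs_l\odot\bc_l+\sigma_l'(\bs_l)\odot\dot\bc_l\big).
\end{gathered}
\end{equation}
Moreover $X_u=F+\dot F$ has mean zero, and
\begin{equation}\label{eq:gradX}
\nabla_xX_u=d^{-1/2}(\bc_0+\dot\bc_0).
\end{equation}
In these recursions, a matrix is only ever applied to a centered vector. This is the structure we use.

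\subsection{Approximation by Lipschitz vectors}

For $\bv\in\RR^d$, put $|\bv|_r=(d^{-1}\sum_i|\bv[i]|^r)^{1/r}$. For random $\bv$, put
$\|\bv\|_{q,r}=(\EE|\bv|_r^q)^{1/q}$.

\begin{definition}
A family $\bv=\bv(u;x)\in\RR^d$ is {\bf regular} if there is a constant $A\ge1$ such that, for every
$M\ge2$, some family $\bv^M$ satisfies the following for all $u,u'\in\Theta^2$.
\begin{enumerate}[(R1)]
\item $\|\bv^M\|_\infty\le M^A$, and $x\mapsto\bv^M$ is $M^A$-Lipschitz for Euclidean norms.
\item $\|\bv^M(u)-\bv^M(u')\|_{M,2}\le M^A\|u-u'\|_n$.
\item $\|\bv-\bv^M\|_{M,2}\le Ae^{-M/A}$.
\end{enumerate}
\end{definition}

Apply $|\bw|_6\le|\bw|_2^{1/3}\|\bw\|_\infty^{2/3}$ to the differences
$\bv^{2^{j+1}M}-\bv^{2^jM}$ and sum over $j\ge0$. After enlarging $A$, this shows that every regular
family satisfies
\begin{equation}\label{eq:six}
\|\bv-\bv^M\|_{M,6}\le Ae^{-M/A},\qquad\text{and in particular}\quad\|\bv\|_{4,6}\le C.
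\end{equation}

\begin{lemma}\label{lem:closure}
\begin{enumerate}[(a)]
\item Let $\psi:\RR^k\to\RR$ be fixed, with
$|\psi(a)-\psi(b)|\le C(1+\|a\|_2+\|b\|_2)^2\|a-b\|_2$. Applied entrywise to $k$ regular families, it
gives a regular family.
\item Let $\bv$ be regular or equal to $x$. Let $\mathbf B(u)$ be one of $\Id,\bW_l,\dot\bW_l$ or their
transposes. Then $\mathbf B\,\sC\bv$ is regular.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), apply $\psi$ to the approximants of index $3M$. They take values in a box on which $\psi$ is
bounded by $M^C$ and is $M^C$-Lipschitz. This gives (R1) and (R2). Let $\be$ be the entrywise sum of the
absolute errors of these approximants. Entry $i$ of the output has error at most
$M^C(\be[i]+\be[i]^3)$. The $\|\cdot\|_{M,2}$-norm of the output error is therefore at most
$M^C(\|\be\|_{3M,6}+\|\be\|_{3M,6}^3)$, and \eqref{eq:six} gives (R3).

For (b), put $\tilde\bv=\mathbf B\,\sC\bv^M$, with $x^M=x$. It satisfies (R3) after enlarging $A$, and
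has Lipschitz constant at most $\Lambda=\rho M^A$. By Lemma \ref{lem:tools}(b), every deterministic
vector $\mathbf b$ satisfies
\[\|\<\mathbf b,\sC\bv^M\>\|_{L^M}\le CM^{A+1/2}\|\mathbf b\|_2.\]
Apply this to the rows of $\mathbf B(u)-\mathbf B(u')$ and use Minkowski's inequality in $L^{M/2}$:
\[\|(\mathbf B(u)-\mathbf B(u'))\sC\bv^M\|_{M,2}
\le CM^{A+1/2}\frac{\|\mathbf B(u)-\mathbf B(u')\|_{\mathrm F}}{\sqrt d}
\le C'M^{A+1/2}\|u-u'\|_n.\]
Together with (R2) for $\bv^M$, this gives (R2) for $\tilde\bv$. Finally, clip the entries of
$\tilde\bv$ at $\pm\Lambda M$. This gives (R1) and preserves (R2). Each entry is centered and
$\Lambda$-Lipschitz, so clipping changes it in $L^M$ by at most
\[\|\tilde\bv[i]\|_{L^{2M}}\,\big(2e^{-M^2/2}\big)^{1/(2M)}\le C\Lambda\sqrt M\,e^{-M/4}.\]
Hence (R3) is preserved as well.
\end{proof}

The families $\bmm_l$ and $\dot\bmm_l$ are regular, as their own approximants. By Lemma
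\ref{lem:closure}, all of $\bs_l,\bh_l,\bc_l,\dot\bs_l,\dot\bh_l,\dot\bc_l$ are regular, as are the
entrywise products in \eqref{eq:dots}. In the rest of this appendix, let $\bv=\bc_0+\dot\bc_0$ and let
$A$ be its regularity constant.

\subsection{Moments and increments}

\begin{lemma}\label{lem:moments}
We have $\|X_u\|_{L^q}\le Cq^{2/3}$ for all $q\ge2$ and $u\in\Theta^2$.
\end{lemma}
\begin{proof}
First let $q\le d^{1/(2A+1)}$. The function $|\bv^q|_2$ is $d^{-1/2}q^A$-Lipschitz in $x$, and its mean
is bounded by (R3) and \eqref{eq:six}. Hence
\[\|\bv\|_{q,2}\le C+Cd^{-1/2}q^{A+1/2}\le C'.\]
By \eqref{eq:gradX} and Lemma \ref{lem:tools}(b), $\|X_u\|_{L^q}\le C\sqrt q$.

For larger $q$, it suffices to show that $\|X_u\|_{L^q}\le(\log d)^C\sqrt q$. Call a vector \emph{tame}
if it equals $\bk+\br$, where $\bk$ is centered and $(\log d)^C$-Lipschitz, and $\|\br\|_2$ has
$L^q$-norm at most $(\log d)^C\sqrt q$ for all $q\ge2$. Each $\bh_l$ is centered and $C$-Lipschitz, so it
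is tame.

Suppose $\dot\bh_{l-1}$ is tame. Then $\dot\bs_l=\bk+\br$ is tame. Let $\Lambda=(\log d)^C$ bound the
Lipschitz constant of $\bk$, and let $\bar\bk$ be $\bk$ with its entries clipped at $\pm\Lambda\log d$.
The function $\|\bk-\bar\bk\|_2$ is the distance from $\bk$ to a cube, so it is $\Lambda$-Lipschitz. Its
second moment is at most $Cd\Lambda^2e^{-(\log d)^2/4}\le C'\Lambda^2$. Its $L^q$-norm is therefore at
most $C\Lambda\sqrt q$. Also $\sigma_l'(\bs_l)\odot\bar\bk$ is $C\Lambda\log d$-Lipschitz. Thus
\[\dot\bh_l=\sC\big(\sigma_l'(\bs_l)\odot\bar\bk\big)
+\sC\big(\sigma_l'(\bs_l)\odot(\br+\bk-\bar\bk)\big)\]
is tame. By induction, every $\dot\bh_l$ is tame. Finally,
\[X_u=d^{-1/2}\sum_l\big(\<\bw_l+\dot\bw_l,\bh_l\>+\<\bw_l,\dot\bh_l\>\big).\]
The vectors $\bw_l,\dot\bw_l$ are deterministic, with $|\bw_l|_2,|\dot\bw_l|_2\le C$ by \eqref{eq:back}
and \eqref{eq:six}. Lemma \ref{lem:tools}(b) bounds the contribution of the Lipschitz parts, and
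Cauchy--Schwarz bounds that of the remainders.
\end{proof}

Summing the exponential series, Lemma \ref{lem:moments} gives Assumption \ref{ass:model}(2). For
Assumption \ref{ass:model}(3), let $\epsilon=\|u-u'\|_n$ and $M=\epsilon^{-1/(2A)}$. If $2\le q\le M$,
then \eqref{eq:gradX}, (R2), (R3), and Lemma \ref{lem:tools}(b) give
\[\|X_u-X_{u'}\|_{L^q}\le C\sqrt q\,\big(M^A\epsilon+2Ae^{-M/A}\big)\le C'\sqrt{q\epsilon}.\]
If $q\ge\max(M,2)$, then Lemma \ref{lem:moments} gives the bound $Cq^{2/3}\le Cq\,\epsilon^{1/(6A)}$. So
Assumption \ref{ass:model}(3) holds with $\gamma=1/(6A)$.

\subsection{The central limit theorem}

The Jacobians $\mathbf J_l=\partial\bs_l/\partial x$ have bounded operator norm, and the chain rule gives
\[\nabla_x^2F=d^{-1/2}\sum_{l=1}^D\mathbf J_l^\top
\diag\big(\sigma_l''(\bs_l)\odot\bc_l\big)\mathbf J_l.\]
Since $\|\bc_l\|_\infty\le d^{1/6}|\bc_l|_6$, the bound \eqref{eq:six} shows that, uniformly on $\Theta$,
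\[\big(\EE\|\nabla_x^2F\|_\op^4\big)^{1/4}\le Cd^{-1/3},\qquad\EE\|\nabla_xF\|_2^4\le C.\]
Take any sequences $\bth_1,\ldots,\bth_k\in\Theta$, and any subsequence along which the matrix
$(K(\bth_i,\bth_j))$ converges. Consider a fixed linear combination of the $F(\bth_j;x)$. If its limiting
variance is positive, it is asymptotically normal by Lemma \ref{lem:tools}(c). Otherwise it tends to zero.
The Cram\'er--Wold theorem now shows that the model is pointwise Gaussian. This completes the proof of
Theorem \ref{thm:net}. \qed

\section{Auxiliary proofs}

\subsection{Estimation of the test error}

\begin{proof}[Proof of Corollary \ref{cor:test}]
Given $\be$ and the $\bep_s$, the algorithm is admissible, with $L$ and $\omega$ not depending on these
vectors. Define its state evolution conditionally on them. Theorem \ref{thm:main} holds uniformly over
test functions that are 1-Lipschitz for the metric $\min(1,\|\cdot\|_*)$. By Kantorovich--Rubinstein
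duality, there is a coupling under which $\|\bz_s-\bZ_s\|_*$ and $\|\bv_s-\bV_s\|_n$ tend to zero in
probability for all $s\le t$.

For $r\ge s$, the vector $\bep_r$ is independent of the bounded vector $\bv_s-\kappa\bep_s$. So the matrix
$(n^{-1}\<\bep_r,\bv_s\>)_{1\le r,s<t}$ is within $o_\PP(1)$ of a bounded triangular matrix with diagonal
$\kappa$. Its inverse exists and is bounded with probability tending to one. Also $\|\bz_t\|_*$ is tight,
by \eqref{eq:holder}. Hence $\hat\bz_t$ is within $o_\PP(1)$ in $\|\cdot\|_*$ of the expression
\eqref{eq:iv} evaluated at $\bZ_t$ and $\bV_{1:(t-1)}$.

By \eqref{eq:seZ}, the memory term cancels exactly in that expression, leaving
\[\bze_t-\bV_{1:(t-1)}\big(\bep_{1:(t-1)}^\top\bV_{1:(t-1)}\big)^{-1}\bep_{1:(t-1)}^\top\bze_t.\]
The second term is $o_\PP(1)$ in $\|\cdot\|_*$, because $n^{-1}\<\bep_r,\bze_t\>$ is conditionally centered
Gaussian with variance $O(1/n)$.

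Let $\bar\psi(a)$ be the conditional mean of $\psi(\bze_t[1],\bze_0[1]+a)$. The empirical average in the
corollary is $n^{-1}\sum_i\bar\psi(\be[i])+o_\PP(1)$, by the conditional law of large numbers. This equals
$\EE_e\bar\psi(e)+o_\PP(1)$, since $\bar\psi$ is uniformly bounded and Lipschitz and the empirical law of
$\be$ converges in $d_\BL$.

Finally, Theorem \ref{thm:main} gives $K(\bth_r,\bth_s)=\bOm[r,s]+o_\PP(1)$ for $r,s\in\{0,t\}$. By the
uniformity in Definition \ref{def:clt}, the test error is also $\EE_e\bar\psi(e)+o_\PP(1)$.
\end{proof}

\subsection{Auxiliary lemmas}

\begin{lemma}[Gaussian inequalities]\label{lem:tools}
\begin{enumerate}[(a)]
\item Let $E\subset\RR^{\mathbb N}$ have standard Gaussian measure at least $1/4$. For $r\ge1$, the set
$E+\{h:\|h\|_{\ell_2}\le r\}$ has measure at least $1-e^{-(r-1)^2/2}$.
\item Let $x\sim\cN(0,\Id_d)$ and $Y=f(x)$ with $f$ locally Lipschitz. For $q\ge2$,
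\[\|Y-\EE Y\|_{L^q}\le C\sqrt q\,\big(\EE\|\nabla f(x)\|_2^q\big)^{1/q}.\]
If $f$ is $\Lambda$-Lipschitz, then $\PP[|Y-\EE Y|>\Lambda r]\le2e^{-r^2/2}$.
\item If in addition $f$ is $C^2$ and $Y$ has a finite fourth moment and variance $\sigma^2>0$, then the
total variation distance from $Y$ to $\cN(\EE Y,\sigma^2)$ is at most
\[2\sqrt5\,\sigma^{-2}\big(\EE\|\nabla f(x)\|_2^4\big)^{1/4}
\big(\EE\|\nabla^2f(x)\|_\op^4\big)^{1/4}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the Gaussian isoperimetric inequality \cite{Borell}. For (b), see
\cite[Chapter 2]{Pisier}. Part (c) is \cite[Theorem 2.2]{Chatterjee}.
\end{proof}

\end{document}
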